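# Large System Analysis of Edge Sampling in Weighted Graphs: Cut Sparsifiers below the Ramanujan Bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper, we study how accurately the cuts of an arbitrary weighted graph on $n$ vertices can be preserved by a reweighted subgraph with $dn/2$ edges, when $d$ is large. The best known relative error is $2\sqrt2/\sqrt d$ to leading order, and a spectral guarantee cannot in general go below the Ramanujan value $2/\sqrt d$. We prove that every graph admits the error $(2\sqrt{2/\pi}+o(1))/\sqrt d$, where $2\sqrt{2/\pi}=1.595\ldots$, uniformly in $n$ and in the weights. This constant was known for the complete graph, and its extension to all graphs answers a question of Chen, Shi and Trevisan. The proof views the sampling noise as a random matrix with a variance profile, and selects the profile through coupled fixed-point equations of the kind that define deterministic equivalents. We derive (i) the sampling rates, (ii) a bound on the error of all cuts up to a small additive term, (iii) a duality argument that removes this term and (iv) a lower bound showing that the constant cannot be smaller than $4/\pi=1.273\ldots$.

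## I. Introduction

Benczúr and Karger [1] discovered that the cuts of any weighted graph on $n$ vertices can be preserved within a factor $1\pm\epsilon$ by a reweighted subgraph with $O(\epsilon^{-2}n\log n)$ edges. Such a subgraph is called a *cut sparsifier*. Spielman and Teng [2] introduced the stronger notion of a *spectral sparsifier*, which preserves the whole Laplacian quadratic form. Batson, Spielman and Srivastava [3] then removed the logarithm for both notions. With $dn/2$ edges, their sparsifier has error $(2\sqrt2+o(1))/\sqrt d$.

The order $1/\sqrt d$ is optimal even for cuts [4], so the remaining question is the constant. For spectral sparsifiers it is at least $2$, the value attained by Ramanujan graphs as approximations of the complete graph [5]. Cuts test the quadratic form only on Boolean vectors, and a smaller constant is therefore conceivable. To obtain it, one must exploit the Boolean constraint without losing control of small cuts or of widely varying weights.

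Our approach borrows from the large system analysis of Wagner, Couillet, Debbah and Slock [6]. There, a random matrix whose columns have different covariances is summarized by one scalar per column. These scalars solve coupled fixed-point equations, and the design parameters are optimized on the resulting *deterministic equivalent*. We attach one scalar to each vertex and treat the variance profile itself as the design parameter. The equations then determine how often each edge is sampled, and they reduce the analysis of all cuts to one scalar inequality per vertex.

### A. Related Literature

The closest work is that of Chen, Shi and Trevisan [7]. They proved that a random $d$-regular graph is a cut sparsifier of the complete graph with error $(2\sqrt{2/\pi}+o(1))/\sqrt d$, as first $n$ and then $d$ grow large. Their constant is the replica-symmetric bound for the Sherrington–Kirkpatrick model, and their proof relies on the symmetry of the complete graph. In [7, Sec. 1.4] they ask whether all graphs have cut sparsifiers with error below $1.6/\sqrt d$, up to lower order terms. They note that no approach was available to go below $2/\sqrt d$, or even below $2\sqrt2/\sqrt d$. Other constructions of linear size, such as [8], [9], give new proofs or faster algorithms. We know of no published improvement of the constant in [3] for general graphs.

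Several of our steps adapt known ideas. The fixed-point equations for variance profiles go back to [10], [11]. Our Gaussian comparison is a variant of Chevet's inequality in Gordon's form [12]. Covering the possible local averages by a small net is the mean-field technique of [13], [14]. The passage from Poisson to Gaussian variables follows [15], [16]. The hierarchy of strongly connected sets comes from [1], counting cuts through tree packings from [17], and the view of sparsifiers as points of a convex body from [8].

### B. Contributions of the Present Work

The results are the following.

- Every weighted graph has a cut sparsifier with at most $dn/2$ edges and error $(2\sqrt{2/\pi}+O((\log d)^{-1/3}))/\sqrt d$. This answers the question in [7] and asymptotically divides the number of edges in [3] by $\pi$.
- For an arbitrary weighted multigraph, we give a sampling rule and a non-asymptotic bound on its worst cut error, with relative part $2\sqrt{2/\pi}/\sqrt d$ and an explicit additive part.
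- An additive error in a cut approximation can always be removed by a change of the weights that is controlled in $\ell_1$ norm. The bound does not depend on $n$.
- Some graphs require the error $(4/\pi-o(1))/\sqrt d$, whatever weights are used.

Section II sets up the model. Section III derives the variance profile and the error bound, and Section IV removes the additive term. Section V states the results for arbitrary graphs, and Section VI concludes. The longer proofs are deferred to Appendices I–IV, and the tools they use are collected in Appendix V.

*Notation*: For a vertex set $S$, $\partial S$ is the set of edges with exactly one end in $S$. For an edge vector $x$, we write $x(F)=\sum_{e\in F}x_e$ if $F$ is an edge set and $x(c)=\sum_ex_ec_e$ if $c$ is an edge vector. Vectors on a subset of the edges are extended by zero. We set $(x)_+=\max(x,0)$, and $\log$ is the natural logarithm. The letter $C$ and the constants in $O(\cdot)$ are absolute and may change from line to line. Throughout, $d\ge4$ and
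$$\rho\triangleq 2/\sqrt d,\qquad \kappa\triangleq\sqrt{2/\pi}.$$

## II. System Model

### A. Sparsification Model

Let $G=(V,E,w)$ be a simple undirected graph with $n$ vertices and positive weights. A nonnegative vector $w'\in\mathbb R^E$ is a *cut sparsifier with error $\epsilon$* if
$$|w'(\partial S)-w(\partial S)|\le\epsilon\,w(\partial S)\qquad\text{for all }S\subseteq V.$$
Its edges are those with $w'_e>0$.

### B. Sampling Model

We will sample from contractions of subgraphs of $G$. Consider therefore a multigraph $(A,F,w)$ with $N=|A|$ vertices, positive weights, no loops and no isolated vertices. We write $e=ab$ if $e$ has ends $a$ and $b$. A sum $\sum_{e=ab}$ with only $a$ fixed runs over all edges at $a$.

Given a *variance profile* $(v_e)_{e\in F}$ with $v_e>0$, let $\xi_e$ be independent Poisson variables with means
$$p_e\triangleq\frac{w_e^2}{\rho^2v_e}.$$
Edge $e$ is *sampled* if $\xi_e>0$. The unbiased estimate of its weight is
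$$w_e\xi_e/p_e=w_e+\rho X_e,$$
where $X_e$ has mean zero and variance $v_e$. Define
$$D_a\triangleq\sum_{e=ab}X_e,\qquad\sigma_a^2\triangleq\sum_{e=ab}v_e=\mathbb ED_a^2.$$
We compensate the degree errors $D_a$ by passing to
$$Y_e\triangleq X_e-v_e\left(\frac{D_a}{\sigma_a^2}+\frac{D_b}{\sigma_b^2}\right),\qquad e=ab.$$
For $c\in\{0,1\}^F$, let $\bar c_a\triangleq\sigma_a^{-2}\sum_{e=ab}v_ec_e\in[0,1]$. Exchanging the sums gives
$$Y(c)=\sum_{e=ab\in F}X_e\,(c_e-\bar c_a-\bar c_b).\tag{1}$$
Since $\sum_ev_e(\bar c_a+\bar c_b)^2\le2\sum_a\sigma_a^2\bar c_a^2=2\sum_ev_ec_e(\bar c_a+\bar c_b)$, we have
$$\operatorname{Var}Y(c)\le v(c).\tag{2}$$

### C. Cut Model

A cut of $G$ may split a set of vertices that has been contracted. To cover this case, we allow the patterns
$$c_e(z,t)\triangleq\tfrac12\,(1-\zeta_e^zt_at_b),\qquad e=ab,\quad t\in\{\pm1\}^A,\quad z\in\mathcal Z.\tag{3}$$
Here $\mathcal Z$ is a finite set, and each $z$ has a signing $\zeta^z\in\{\pm1\}^F$ and a cost $\psi(z)\ge0$. One element of $\mathcal Z$ is required to have all signs $+1$ and cost zero. It yields the ordinary cuts of the multigraph.

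## III. A Deterministic Bound on the Cut Error

### A. Choice of the Variance Profile

Fix a regularization parameter $\alpha>0$.

**Proposition 1.** *The system of $N$ equations*
$$\sigma_a^2=\sum_{e=ab}\frac{w_e}{1/\sigma_a+1/\sigma_b+\alpha},\qquad a\in A,\tag{4}$$
*has a unique positive solution. The profile*
$$v_e\triangleq\frac{w_e}{1/\sigma_a+1/\sigma_b+\alpha},\qquad e=ab,\tag{5}$$
*satisfies*
$$\sum_ep_e\le\frac d2\,\big(N+\alpha w(F)\big),\tag{6}$$
$$w(c)=\sum_a\sigma_a\bar c_a+\alpha\,v(c)\qquad\text{for all }c\in\{0,1\}^F.\tag{7}$$
*If every weighted degree is at least $s$, then $\sigma_a\ge\min(s/3,1/\alpha)$ for all $a$.*

*Proof:* Let $f_a(\sigma)$ be the square root of the right-hand side of (4). The map $f$ is monotone, and $f(\lambda\sigma)\le\sqrt\lambda f(\sigma)$ for $\lambda\ge1$. It is thus a contraction for the complete metric $\max_a|\log\sigma_a-\log\sigma'_a|$, which gives existence and uniqueness.

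Next, $p_e=\frac d4v_e(1/\sigma_a+1/\sigma_b+\alpha)^2\le\frac d4\,[2v_e(\sigma_a^{-2}+\sigma_b^{-2})+2\alpha w_e]$, and summation gives (6). Identity (7) follows from $w_e=v_e(1/\sigma_a+1/\sigma_b+\alpha)$. At a vertex minimizing $\sigma_a$, (4) yields $2\sigma_a+\alpha\sigma_a^2\ge s$, which proves the last claim. ∎

From now on $v$ is given by (5). Let $v_{ab}$ and $w_{ab}$ be the sums of $v_e$ and $w_e$ over the edges joining $a$ and $b$. Define the stochastic matrix $\mathbf J$ by
$$[\mathbf J]_{ab}\triangleq v_{ab}/\sigma_a^2.$$

**Remark 1.** Take $\alpha=0$, and put $\gamma_a=1/\sigma_a$ and $d_a=\sum_bw_{ab}$. Then (4) and (5) imply
$$\gamma_a=\Big(d_a-\sum_bv_{ab}\gamma_b\Big)^{-1}.$$
These are the deterministic equivalent equations for the diagonal of $(\operatorname{diag}(d_a)-\mathbf X)^{-1}$, where $\mathbf X$ is symmetric with variance profile $v_{ab}$. For a bipartite graph, eliminating one side gives formally the system of [6, Theorem 1] with diagonal correlation matrices. The Jacobian of the right-hand side is $\mathbf J$. The profile (5) makes it stochastic, so that every vertex is at the limit of stability and none is oversampled. Our proofs use these equations but not the convergence theorem of [6], because a resolvent does not see the Boolean constraint.

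### B. Error of the Worst Cut

**Theorem 1.** *Let $\Omega\triangleq\log\sum_{z\in\mathcal Z}\exp(-\alpha\psi(z))$ and*
$$\Delta\triangleq\max_{z,t}\big\{|Y(c(z,t))|-\kappa\,w(c(z,t))-2\psi(z)\big\}\ge0.$$
*Then*
$$\mathbb E\Delta\le C\left[\sqrt{\frac{w(F)}\alpha}\,N^{1/3}(\operatorname{tr}\mathbf J^2)^{1/6}+\rho^{1/3}\Big(w(F)+\frac N\alpha\Big)+\frac\Omega\alpha\right].\tag{8}$$

*Proof:* See Appendix I. ∎

The weights $w+\rho Y$ may be slightly negative. The next statement corrects this.

**Corollary 1.** *Let $\hat w_e\triangleq(w_e+(1-\sqrt\rho)\rho Y_e)_+$. There is a random variable $\Delta'\ge0$ obeying (8) such that, for all $c=c(z,t)$,*
$$|\hat w(c)-w(c)|\le\rho\,\big[\kappa\,w(c)+2\psi(z)+\Delta'\big].$$
*Moreover, $\mathbb E\sum_{e:\xi_e=0}\hat w_e\le2\sqrt\rho\,w(F)$.*

*Proof:* Before the positive part is taken, the weight of $e=ab$ is
$$(1-\sqrt\rho)\frac{w_e\xi_e}{p_e}+\sqrt\rho\,w_e-(1-\sqrt\rho)\rho\,v_e\Big(\frac{D_a}{\sigma_a^2}+\frac{D_b}{\sigma_b^2}\Big).$$
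As $w_e\ge v_e(1/\sigma_a+1/\sigma_b)$, the negative parts sum to at most
$$\sum_a(\rho|D_a|-\sqrt\rho\,\sigma_a)_+\le\rho^{3/2}\sum_aD_a^2/\sigma_a.$$
By (7) with $c\equiv1$, we have $\sum_a\sigma_a\le w(F)$. Hence $\Delta'=\Delta+\sqrt\rho\sum_aD_a^2/\sigma_a$ has the required properties. The unsampled edges carry weight at most $\sqrt\rho\,w(F)+\rho\sum_a|D_a|$, and $\mathbb E|D_a|\le\sigma_a$. ∎

## IV. Removal of the Additive Error

An additive term cannot be avoided under independent sampling. For fixed $d$ and large $n$, some vertices receive no sampled edge at all. The following deterministic result repairs all such failures at once.

**Theorem 2.** *Let $(V,E)$ be a graph and $F\subseteq E$. Let $w,\hat w\in\mathbb R^F$ and $u\in\mathbb R^E$ be nonnegative, and let $\Delta\ge0$. Suppose that*
$$|\hat w(\partial S)-w(\partial S)|\le u(\partial S)+\Delta\qquad\text{for all }S\subseteq V.\tag{9}$$
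*Then for every $\theta\in(0,1]$ there is a nonnegative $w^\star\in\mathbb R^F$ with $\|w^\star-\hat w\|_1\le8\Delta/\theta$ and*
$$|w^\star(\partial S)-w(\partial S)|\le(1+\theta)\,u(\partial S)+2\theta\,w(\partial S)\qquad\text{for all }S\subseteq V.$$

*Proof:* See Appendix II. ∎

The vector $w^\star$ need not be sparse. In our application it puts little weight on the unsampled edges, and this part can be sparsified separately at negligible cost.

## V. Number of Edges for Arbitrary Graphs

### A. Upper Bound

**Theorem 3.** *There are absolute constants $C$ and $d_0$ such that, for every $d\ge d_0$, every weighted graph on $n$ vertices has a cut sparsifier with at most $dn/2$ edges and error*
$$\epsilon\le\frac{2\sqrt{2/\pi}+C(\log d)^{-1/3}}{\sqrt d}.$$

*Proof:* See Appendix III. ∎

**Corollary 2.** *As $\epsilon\to0$, every weighted graph on $n$ vertices has a cut sparsifier with error $\epsilon$ and at most $(4/\pi+o(1))\,n/\epsilon^2$ edges. The $o(1)$ term depends only on $\epsilon$.*

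*Proof:* Apply Theorem 3 with $d=(8/\pi+o(1))/\epsilon^2$. ∎

### B. Lower Bound

**Proposition 2.** *For every large $d$ there are arbitrarily large graphs for which each cut sparsifier with at most $dn/2$ edges has error at least $(4/\pi-Cd^{-1/4})/\sqrt d$.*

*Proof:* See Appendix IV. ∎

### C. Discussion

The table lists the leading constant in $\epsilon\sqrt d$.

| Statement | Graphs | Constant |
|---|---|---|
| Spectral and cut upper bound [3] | all | $2.828\ldots$ |
| Spectral lower bound [5] | expanders of large girth | $2$ |
| Cut upper bound [7] | complete | $1.595\ldots$ |
| Cut upper bound, Theorem 3 | all | $1.595\ldots$ |
| Cut lower bound, Proposition 2 | expanders of large girth | $1.273\ldots$ |

By the second row, no theorem on spectral sparsifiers can imply Theorem 3. The result has two limitations. It is an existence statement, since Theorem 2 involves a linear program with exponentially many constraints. The threshold $d_0$ produced by the proof is also very large.

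## VI. Conclusion

We have shown that the cut error proved in [7] for the complete graph is achievable for every weighted graph. The sampling rates come from one fixed-point equation per vertex, and the local failures of independent sampling are repaired by duality. The optimal asymptotic constant lies between $4/\pi$ and $2\sqrt{2/\pi}$. Its exact value, and a polynomial-time construction, remain open.

## Appendix I: Proof of Theorem 1

In Parts A–C, the $X_e$ are replaced by independent centered Gaussian variables of variance $v_e$. Part A groups the vectors $t$ into cells on which the local averages are nearly constant. Part B bounds one cell, and Part C combines the cells and the signings. Part D returns to Poisson variables.

Write $\Sigma=v(F)$ and $\tau=\operatorname{tr}\mathbf J^2$. Then $\sum_a\sigma_a^2=2\Sigma$, $\Sigma\le w(F)/\alpha$ and $0<\tau\le N$. Set $\delta=(\tau/N)^{1/3}\le1$.

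### A. Covering of the Local Averages

Fix a signing $\zeta=\zeta^z$ and define
$$\mu_a(t)\triangleq\sigma_a^{-2}\sum_{e=ab}v_e\zeta_et_b\in[-1,1].$$
For $c=c(z,t)$ we have $\bar c_a=(1-t_a\mu_a(t))/2$, and (1) becomes
$$Y(c)=-\frac12\sum_{e=ab\in F}X_e\big(1+\zeta_et_at_b-t_a\mu_a(t)-t_b\mu_b(t)\big).\tag{10}$$
For independent standard Gaussian variables $g_a$, the Cauchy–Schwarz inequality gives
$$\mathbb E\max_t\sum_ag_a\sigma_a\mu_a(t)\le\sum_b\Big(\sum_a\frac{v_{ab}^2}{\sigma_a^2}\Big)^{1/2}\le\Big(\sum_b\sigma_b^2\Big)^{1/2}\Big(\sum_{a,b}\frac{v_{ab}^2}{\sigma_a^2\sigma_b^2}\Big)^{1/2}=\sqrt{2\Sigma\tau}.$$
Apply Lemma 1(b) to a maximal $\delta\sqrt\Sigma$-separated subset of the vectors $(\sigma_a\mu_a(t))_a$. This partitions $\{\pm1\}^A$ into at most $\exp(C\tau/\delta^2)$ cells. Each cell has a center $\nu\in[-1,1]^A$ such that
$$\sum_a\sigma_a^2(\mu_a(t)-\nu_a)^2\le\delta^2\Sigma\qquad\text{for all }t\text{ in the cell}.\tag{11}$$

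### B. Comparison on One Cell

Let $H(t)$ be the right-hand side of (10) with $\mu(t)$ replaced by $\nu$. By (11),
$$Y(c)-\kappa\sum_a\sigma_a\bar c_a\le H(t)-\frac\kappa2\sum_a\sigma_a(1-t_a\nu_a)+\frac{\delta\sqrt\Sigma}2\Big[\Big(\sum_a\frac{D_a^2}{\sigma_a^2}\Big)^{1/2}+\sqrt N\Big].\tag{12}$$
The last term does not depend on $t$ and has mean at most $\delta\sqrt{N\Sigma}$.

Let $t,t'$ lie in the cell and let $I=\{a:t_a\ne t'_a\}$. Consider the contribution of an edge $e=ab$ to $\mathbb E(H(t)-H(t'))^2$.

- If $a,b\notin I$, it is zero.
- If $a\in I$ and $b\notin I$, it is $v_e(\zeta_et_b-\nu_a)^2$.
- If $a,b\in I$, it is $v_e(t_a\nu_a+t_b\nu_b)^2\le v_e[(1+\nu_a^2)+(1+\nu_b^2)]$.

Consequently,
$$\begin{aligned}\mathbb E(H(t)-H(t'))^2&\le\sum_{a\in I}\sum_{e=ab}\frac{v_e}2\big[(\zeta_et_b-\nu_a)^2+(\zeta_et'_b-\nu_a)^2\big]\\&=\sum_{a\in I}\sigma_a^2\big[1+\nu_a^2-\nu_a(\mu_a(t)+\mu_a(t'))\big]\\&\le\sum_{a\in I}\sigma_a^2(1-\nu_a^2)+4\delta\Sigma.\end{aligned}$$
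The last step uses $\sum_a\sigma_a^2|\mu_a(t)-\nu_a|\le\sqrt2\,\delta\Sigma$, which follows from (11). For $t\ne t'$, the final expression is the increment variance of
$$H'(t)=\frac12\sum_ag_at_a\sigma_a\sqrt{1-\nu_a^2}+\sqrt{2\delta\Sigma}\;g'_t,$$
where all $g_a$ and $g'_t$ are independent standard Gaussian variables.

We apply Lemma 1(a) on the cell and then enlarge the maximum to all $t\in\{\pm1\}^A$. The sum over the vertices can now be maximized term by term, and we obtain
$$\begin{aligned}&\mathbb E\max_{t\in\text{cell}}\Big\{H(t)-\frac\kappa2\sum_a\sigma_a(1-t_a\nu_a)\Big\}\\&\qquad\le\frac12\sum_a\sigma_a\Big(\mathbb E\big|g_a\sqrt{1-\nu_a^2}+\kappa\nu_a\big|-\kappa\Big)+2\sqrt{\delta N\Sigma}.\end{aligned}$$
By Lemma 3, every term of the sum is nonpositive. Together with (12), this shows that the maximum of $Y(c)-\kappa\sum_a\sigma_a\bar c_a$ over a cell has mean at most $3\sqrt{\delta N\Sigma}$.

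### C. Combination of Cells and Signings

By (2), the maximum over a cell is a $\sqrt\Sigma$-Lipschitz function of the variables $X_e/\sqrt{v_e}$. Lemma 1(c) therefore gives, for each $z$,
$$\mathbb E\max_t\Big\{Y(c)-\kappa\sum_a\sigma_a\bar c_a\Big\}\le3\sqrt{\delta N\Sigma}+C\frac{\sqrt{\Sigma\tau}}\delta\le\Delta_0\triangleq C\sqrt\Sigma\,N^{1/3}\tau^{1/6}.$$
By (7), (2) and $\kappa>1/2$,
$$\kappa\,w(c)\ge\kappa\sum_a\sigma_a\bar c_a+\frac\alpha2\operatorname{Var}Y(c).$$
Lemma 2 now yields $\mathbb E\exp(\alpha\max_t\{Y(c)-\kappa w(c)\})\le\exp(\alpha\Delta_0)$. We multiply by $\exp(-\alpha\psi(z))$, sum over $z$ and use Jensen's inequality to get
$$\mathbb E\max_{z,t}\{Y(c)-\kappa w(c)-\psi(z)\}\le\Delta_0+\Omega/\alpha.\tag{13}$$

### D. Return to Poisson Variables

Let $\beta=\alpha\rho^{-1/3}\ge\alpha$ and
$$f(X)=\frac1\beta\log\sum_{z,t}\exp\big(\beta[Y(c)-\kappa w(c)-2\psi(z)]\big).$$
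Then
$$\max_{z,t}\{Y(c)-\kappa w(c)-2\psi(z)\}\le f(X)\le\max_{z,t}\{Y(c)-\kappa w(c)-\psi(z)\}+\frac{N+\Omega}\beta.\tag{14}$$
The coefficients in (1) are at most $2$ in modulus, so $|\partial^3f/\partial X_e^3|\le C\beta^2$.

Write each centered Poisson variable $X_e$ as a sum of $k$ i.i.d. centered terms. Replace these terms one at a time by Gaussian terms of the same variance. By Taylor's formula, $\mathbb Ef$ changes by at most $C\beta^2$ times the sum of all third absolute moments. As $k\to\infty$, this sum vanishes for the Gaussian terms. For the Poisson terms of edge $e$, it tends to $p_e(\rho v_e/w_e)^3\le\rho v_e/\alpha$. The total change is thus at most
$$C\beta^2\rho\,\Sigma/\alpha\le C\rho^{1/3}w(F).$$
With (13) and (14), this bounds the mean of the leftmost term of (14) by the right-hand side of (8). The Gaussian law is symmetric, so the same argument applies to $-Y$. Both one-sided maxima are nonnegative, because $c=0$ occurs with cost zero. Hence $\Delta$ is at most their sum. ∎

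## Appendix II: Proof of Theorem 2

The idea is to round an optimal dual solution to a single random cut, to which (9) applies. The rounding is the one behind the classical fact that $y\mapsto1-\exp(-y)$ preserves $\ell_1$ metrics [18].

Put $x=\hat w-w$ and $u'=(1+\theta)u+2\theta w$. Consider the polytope
$$\mathcal K=\{x'\in\mathbb R^F:\ x'\ge-w,\ \ |x'(\partial S)|\le u'(\partial S)\text{ for all }S\},$$
which contains $0$. We must show that the $\ell_1$ distance from $x$ to $\mathcal K$ is at most $8\Delta/\theta$. This distance equals
$$\max_{\|y\|_\infty\le1}\Big\{x(y)-\max_{x'\in\mathcal K}x'(y)\Big\}.\tag{15}$$
Fix such a $y\in\mathbb R^F$. Linear programming duality provides $\chi\ge0$ in $\mathbb R^F$ and two vectors $y^\pm=\sum_S\lambda_S^\pm\mathbf 1_{\partial S}\in\mathbb R^E$, with $\lambda^\pm_S\ge0$, such that
$$y=y^+-y^--\chi\ \text{ on }F,\qquad\max_{x'\in\mathcal K}x'(y)=u'(y^++y^-)+w(\chi).\tag{16}$$

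Define $\phi(s)=(1-\exp(-\theta s))/\theta$ and $\phi^\pm_e=\phi(y_e^\pm)$, so that $0\le\phi^\pm\le y^\pm$. Take each set $S$ an independent Poisson number of times, with mean $\theta\lambda_S^+/2$, and let $S^*$ be the symmetric difference of all the sets taken. An edge $e$ lies in $\partial S^*$ exactly when a Poisson variable of mean $\theta y_e^+/2$ is odd. This has probability $\theta\phi_e^+/2$. Averaging (9) over $S^*$, and doing the same for $\lambda^-$, gives
$$|x(\phi^\pm)|\le u(\phi^\pm)+2\Delta/\theta.\tag{17}$$

Let $\Phi=\phi^++\phi^-$. Since $\phi'=1-\theta\phi$, the mean value theorem gives $\phi_e^+-\phi_e^-=k_e(y_e^+-y_e^-)$ with $0\le k_e\le1$ and $1-k_e\le\theta\Phi_e$. By (16), on $F$,
$$y_e=\phi_e^+-\phi_e^--k_e\chi_e+(1-k_e)y_e.$$
From $x_e\ge-w_e$ we get $-x_ek_e\chi_e\le w_e\chi_e$ and $|x_e|\le x_e+2w_e$. Using $|y_e|\le1$ and then (17),
$$\begin{aligned}x(y)&\le x(\phi^+)-x(\phi^-)+w(\chi)+\theta\,x(\Phi)+2\theta\,w(\Phi)\\&\le(1+\theta)\big[u(\Phi)+4\Delta/\theta\big]+2\theta\,w(\Phi)+w(\chi)\\&\le u'(y^++y^-)+w(\chi)+8\Delta/\theta.\end{aligned}$$
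In view of (15) and (16), this proves the theorem. ∎

## Appendix III: Proof of Theorem 3

We sort the edges into bands of comparable connectivity, sample each band after a contraction, and repair it with Theorem 2. The weight left on unsampled edges is then sparsified in a single step.

Components can be treated separately, and a component with at most $d$ vertices can be kept unchanged. We may thus assume that $G$ is connected and $n>d$. Throughout, $d$ exceeds a large absolute constant.

### A. Connectivity Levels

Call a vertex set *$s$-strong* if every nontrivial cut of its induced subgraph has weight at least $s$. Singletons are $s$-strong, and so is the union of two intersecting $s$-strong sets. For $j\in\mathbb Z$, the maximal $2^j$-strong sets therefore form a partition $\mathcal P_j$ of $V$, and $\mathcal P_{j+1}$ refines $\mathcal P_j$.

The *level* $j(e)$ is the largest $j$ for which $e$ lies inside a part of $\mathcal P_j$. Let $E_j$ be the set of edges of level $j$, and let $r_j=|\mathcal P_{j+1}|-|\mathcal P_j|$. Then $\sum_jr_j=n-1$. A set $S$ *splits* a part if the part meets both $S$ and its complement. For $z\in\{\pm1\}^V$, we write $\partial z$ for the cut it defines.

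**Proposition 3.** *The levels have the following properties.*

*(a) $w(E_j)\le2^{j+1}r_j$.*

*(b) A set $S$ splits at most $\sum_{j\ge m}2^{-j}w(E_j\cap\partial S)$ parts of $\mathcal P_m$.*

*(c) Choose a root in each part of $\mathcal P_m$, and let $z$ range over the sign vectors equal to $+1$ at all roots. For any $\vartheta_j\ge0$,*
$$\log\sum_z\exp\Big(-\sum_{j\ge m}\vartheta_j2^{1-j}w(E_j\cap\partial z)\Big)\le\sum_{j\ge m}r_j\exp(-\vartheta_j).$$

*(d) Let $w'\in\mathbb R^E$ be nonnegative with $\sum_e2^{-j(e)}w'_e\le\delta(n-1)$, where $0<\delta<1$. Let $\mathbf L$ and $\mathbf L'$ be the Laplacians of $w$ and $w'$ with the row and column of one fixed vertex deleted. Then*
$$\operatorname{tr}\,(\mathbf L+\mathbf L')^{-1}\mathbf L'\le\frac{(n-1)\log18}{\log(1/\delta)}.$$

*Proof:* For $P\in\mathcal P_j$, let $G_{j,P}$ be the multigraph obtained from the subgraph induced on $P$ by contracting the parts of $\mathcal P_{j+1}$. Its edges are the edges of level $j$ in $P$, and its nontrivial cuts have weight at least $2^j$.

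(a) A union of two or more parts of $\mathcal P_{j+1}$ has a nontrivial cut of weight below $2^{j+1}$, and this cut splits none of these parts. Cutting recursively removes all edges of a $p$-vertex graph $G_{j,P}$ in $p-1$ steps. Sum over $P$.

(b) For each split part of $\mathcal P_m$, take the largest $j\ge m$ such that it contains a split part $P\in\mathcal P_j$. Then $S$ induces a nontrivial cut of $G_{j,P}$, which contributes at least $1$ to the sum. Different parts of $\mathcal P_m$ use disjoint sets of edges.

(c) By Lemma 4, each $G_{j,P}$ has a random spanning tree containing $e$ with probability at most $2^{1-j}w_e$. The union $T$ of these trees over $j\ge m$ is a forest whose components are the parts of $\mathcal P_m$. It has $r_j$ edges of level $j$. By Jensen's inequality, the sum over $z$ is at most
$$\mathbb E_T\sum_z\exp\Big(-\sum_{e\in T\cap\partial z}\vartheta_{j(e)}\Big)=\prod_{j\ge m}\big(1+\exp(-\vartheta_j)\big)^{r_j},$$
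because $z\mapsto T\cap\partial z$ is a bijection onto the subsets of $T$.

(d) Let $Z(\cdot)$ denote the weighted number of spanning trees. If a multigraph $\Gamma$ on $p$ vertices has all nontrivial cuts of weight at least $s$, then $Z(\Gamma)\ge(s/2)^{p-1}$. This follows by induction from $(p-1)Z(\Gamma)=\sum_ew_eZ(\Gamma/e)$ and $\sum_ew_e\ge ps/2$, where loops are discarded. Set $\Pi=\prod_j2^{jr_j}$. Combining trees of all the $G_{j,P}$ and using the matrix-tree theorem gives $\det\mathbf L\ge2^{-(n-1)}\Pi$.

Conversely, a spanning tree $T$ has at most $n-|\mathcal P_j|=\sum_{i\ge j}r_i$ edges of level at least $j$. Hence $\prod_{e\in T}2^{j(e)}\le\Pi$. By (a), $\sum_e2^{-j(e)}(w_e+w'_e/\delta)\le3(n-1)$, and so
$$\det(\mathbf L+\mathbf L'/\delta)\le\Pi\,\frac{(3(n-1))^{n-1}}{(n-1)!}\le9^{n-1}\Pi.$$
Let $\lambda_i\in[0,1]$ be the eigenvalues of $(\mathbf L+\mathbf L')^{-1}\mathbf L'$. Then
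$$\delta^{-\sum_i\lambda_i}\le\prod_i\big(1+(1/\delta-1)\lambda_i\big)=\frac{\det(\mathbf L+\mathbf L'/\delta)}{\det(\mathbf L+\mathbf L')}\le18^{n-1}.\qquad∎$$

### B. Reduction of a Band to a Multigraph

Set
$$\Lambda=\log_2d,\qquad L=\lfloor\Lambda/200\rfloor,\qquad\ell=\lceil\sqrt\Lambda\,\rceil,\qquad h=\lceil\Lambda\rceil,\qquad q=d^{1/16}.$$
Let $m$ range over one residue class modulo $L$. *Band $m$* consists of the edges with $m-L\le j(e)<m$. Define
$$R'_m=\sum_{m-L\le j<m+\ell}r_j,\qquad R_m=\sum_{m-L\le j<m+h}r_j\ \ge R'_m.$$
Since $h/L\le C$, we have $\sum_mR_m\le Cn$. By averaging over the residue classes, we can choose one with
$$\sum_mR'_m\le(1+\ell/L)\,n.\tag{18}$$
Fix a band and put $B=2^m$. By Proposition 3(a), its total weight is at most $BR_m$. We process it in three steps.

*1) Merging.* Call the parts of $\mathcal P_{m+h}$ *blocks*. A block is a *hub* if its incident band edges weigh more than $q^4B$. There are at most $2R_m/q^4$ hubs. Whenever the band edges between two blocks that are not hubs weigh at least $B/q^4$, we move their total weight onto one of them and remove them all from the band. This creates at most $q^4R_m$ *merged edges*.

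A merge changes the weight of $\partial S$ only if $S$ splits one of its two blocks. By Proposition 3(b), the total change over all bands is at most
$$\sum_mq^42^m\sum_{j\ge m+h}2^{-j}w(E_j\cap\partial S)\le2d^{-3/4}\,w(\partial S).\tag{19}$$

*2) Contraction.* Call the parts of $\mathcal P_{m+\ell}$ *clusters*, and contract them. The remaining band edges form a loopless multigraph. Each of them lies inside a part of $\mathcal P_{m-L}$. Hence the number of vertices minus the number of components is at most $R'_m$, and there are at most $2R_m$ non-isolated vertices.

A cluster is *special* if it contains a hub or more than $q$ blocks. As $|\mathcal P_{m+h}|-|\mathcal P_{m+\ell}|\le R_m$, at most $4R_m/q$ clusters are special. If neither $a$ nor $b$ is special, then
$$w_{ab}\le q^2\cdot B/q^4=B/q^2.\tag{20}$$

*3) Pruning.* Repeatedly delete a vertex of weighted degree below $B/q$, and set its edges aside. These *pruned edges* weigh at most $2BR_m/q$.

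Let $(A_m,F_m,w)$ be the resulting multigraph and $N_m=|A_m|\le2R_m$. By (20), each of its components contains a special vertex or has more than $q$ vertices. Therefore
$$N_m\le R'_m+6R_m/q.\tag{21}$$

### C. Sampling and Repair of a Band

If $F_m\ne\emptyset$, apply Section III with $\alpha=1/(\Lambda B)$. Proposition 1 gives $\sigma_a\ge B/(3q)$. If neither $a$ nor $b$ is special, then (5) and (20) give $[\mathbf J]_{ba}\le w_{ab}/\sigma_b\le3/q$. Since $\mathbf J$ is stochastic, the pairs involving a given special vertex contribute at most $2$ to $\operatorname{tr}\mathbf J^2$. Thus
$$\operatorname{tr}\mathbf J^2\le8R_m/q+3N_m/q\le14R_m/q.\tag{22}$$

Choose a root in every cluster, and let $\mathcal Z$ be the set of $z\in\{\pm1\}^V$ equal to $+1$ at the roots. For $e\in F_m$ with ends $i,i'$ in $G$, let $\zeta^z_e=z_iz_{i'}$. Define
$$\psi(z)=\sum_{j\ge m+\ell}2^{-(j-m)/2}\,w(E_j\cap\partial z).$$
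The sign vector of any $S\subseteq V$ can be written as $z_it_a$, where $a$ is the cluster of $i$ and $t_a$ is the sign of its root. The indicator of $\partial S\cap F_m$ is then $c(z,t)$ from (3). The edges counted by $\psi$ lie inside clusters, so $\partial z$ and $\partial S$ agree on them.

Let $\Omega_m$ be the quantity $\Omega$ of Theorem 1 for this band. Proposition 3(c), applied to $\mathcal P_{m+\ell}$ with $\vartheta_j=2^{(j-m)/2}/(2\Lambda)$, gives
$$\sum_m\Omega_m\le n\sum_{i\ge\ell}\exp\Big(-\frac{2^{i/2}}{2\Lambda}\Big)\le\frac nd.\tag{23}$$
Corollary 1 now provides weights $\hat w$ on $F_m$. They satisfy (9) with respect to $w|_{F_m}$, with tolerance
$$u_m=\rho\kappa\,w|_{F_m}+2\rho\sum_{j\ge m+\ell}2^{-(j-m)/2}\,w|_{E_j}$$
and additive term $\rho\Delta'_m$. By (8) and (22),
$$\mathbb E\Delta'_m\le CB\Lambda\,(R_md^{-1/96}+\Omega_m).\tag{24}$$
Theorem 2 with $\theta=\rho/\Lambda$ yields $w_m^\star\ge0$ on $F_m$ with $\|w_m^\star-\hat w\|_1\le8\Lambda\Delta'_m$.

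Let $w^\star$ consist of the merged edges, the pruned edges with their original weights, and all the $w_m^\star$. We have $\sum_mu_m\le\rho(\kappa+8\cdot2^{-\ell/2})\,w$. Adding (19) and the bounds of Theorem 2, we obtain for every outcome of the sampling and every $S$,
$$|w^\star(\partial S)-w(\partial S)|\le\rho\,(\kappa+C/\Lambda)\,w(\partial S).\tag{25}$$

### D. Sparsification of the Remainder

Let $Q$ be the number of merged and sampled edges. By (6), (18) and (21),
$$\mathbb EQ\le\sum_m\Big[q^4R_m+\frac d2\Big(N_m+\frac{R_m}\Lambda\Big)\Big]\le\frac{dn}2\,(1+C\Lambda^{-1/2}).$$
Let $w'$ be the restriction of $w^\star$ to the pruned and unsampled edges, and let $M=\sum_e2^{-j(e)}w'_e$. By Corollary 1 and (24), the expected weight of $w'$ in band $m$ is at most
$$2BR_m/q+2\sqrt\rho\,BR_m+8\Lambda\,\mathbb E\Delta'_m\le CB\Lambda^2(R_md^{-1/96}+\Omega_m).$$
In this band, $2^{-j(e)}\le2^L/B\le d^{1/200}/B$. With (23), we get
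$$\mathbb EM\le Cn\Lambda^2d^{1/200-1/96}\le nd^{-1/200}.$$
Fix an outcome for which $Q+d^{1+1/400}M$ does not exceed its mean. Then
$$Q\le\frac{dn}2\,(1+C\Lambda^{-1/2}),\qquad M\le(n-1)\,d^{-1/400}.$$

Proposition 3(d) gives $\operatorname{tr}(\mathbf L+\mathbf L')^{-1}\mathbf L'\le Cn/\Lambda$. Let $\mathbf b_e$ be the signed incidence vector of $e$ with the fixed vertex deleted. Apply Lemma 5 to the vectors $\sqrt{w'_e}\,(\mathbf L+\mathbf L')^{-1/2}\mathbf b_e$ with $\eta=\rho\Lambda^{-1/3}$. This replaces $w'$ by nonnegative weights on at most
$$Cn/(\Lambda\eta^2)\le Cdn\Lambda^{-1/3}$$
edges. Evaluate the quadratic forms at the indicator of the side of a cut that avoids the fixed vertex. The weight of the cut changes by at most $\eta\,(w(\partial S)+w'(\partial S))\le3\eta\,w(\partial S)$, where we used $w'\le w^\star$ and (25).

The final graph has at most $\frac{dn}2(1+C\Lambda^{-1/3})$ edges and error at most $\rho(\kappa+C\Lambda^{-1/3})$. Running the construction with $d(1-C'\Lambda^{-1/3})$ in place of $d$, for a large absolute constant $C'$, proves the theorem. ∎

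## Appendix IV: Proof of Proposition 2

We combine the weighted test functions of [5] with the rounding of Gaussian fields by their signs, as used for regular graphs in [19].

Let $k=\lceil d^{1/4}\rceil$. By [20], for some $D\ge d^2$ there are arbitrarily large $D$-regular graphs of girth above $2k+2$ in which all adjacency eigenvalues but one have modulus at most $2\sqrt D$. Give every edge the weight $1/D$. Then
$$w(\partial S)=(1+O(1/d))\,|S|(n-|S|)/n.\tag{26}$$
Let $w'$ be a cut sparsifier with at most $dn/2$ edges and error $\epsilon$. We may assume $\epsilon\le2/\sqrt d$. Testing singletons and pairs shows that all its weighted degrees are $1+O(d^{-1/2})$ and all its weights are $O(d^{-1/2})$.

Fix a vertex and $j\le k$. The products of $w'$ along the paths of length $j$ from this vertex sum to $(1+O(d^{-1/2}))^j=1+O(d^{-1/4})$. This remains true if one first edge is forbidden. For $s=\pm1$ and independent standard Gaussian variables $g_i$, define
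$$f_i=\sum_{j=0}^k\ \sum_{\text{paths }i=i_0,\ldots,i_j}s^j\sqrt{w'_{i_0i_1}\cdots w'_{i_{j-1}i_j}}\ g_{i_j},\qquad S_s=\{i:f_i>0\}.$$
The neighborhood of radius $k$ of any edge $e=ii'$ is a tree. Hence
$$\mathbb Ef_i^2=(k+1)(1+O(d^{-1/4})),\qquad\mathbb Ef_if_{i'}=2sk\sqrt{w'_e}\,(1+O(d^{-1/4})).$$
Two centered jointly Gaussian variables with correlation $r$ have opposite signs with probability $\frac12-\frac1\pi\arcsin r$. Therefore
$$\mathbb P(e\in\partial S_s)=\frac12-\frac{2s}\pi\sqrt{w'_e}\,(1+O(d^{-1/4})).$$
Let $W=w'(E)=\frac n2(1+O(d^{-1/2}))$. By convexity, $\sum_e(w'_e)^{3/2}\ge W^{3/2}/\sqrt{dn/2}$. With $x=(4/\pi-Cd^{-1/4})/\sqrt d$, it follows that
$$\mathbb Ew'(\partial S_{-1})\ge\tfrac W2(1+x),\qquad\mathbb Ew'(\partial S_{+1})\le\tfrac W2(1-x).$$
Values of $f$ at distance above $2k$ are independent. Thus $|S_s|$ has mean $n/2$ and variance at most $nD^{2k+1}$. For large $n$, (26) gives $\mathbb Ew(\partial S_s)=\frac n4(1+O(1/d))$ for both signs. We conclude that
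$$\frac{1+\epsilon}{1-\epsilon}\ge(1-O(1/d))\,\frac{1+x}{1-x},$$
and so $\epsilon\ge x-O(1/d)$. ∎

## Appendix V: Important Lemmas

In Lemmas 1 and 2, $\mathbf g$ is a standard Gaussian vector.

**Lemma 1** [21], [22].

*(a) (Sudakov–Fernique.) Let $(H_i)$ and $(H'_i)$ be Gaussian vectors with $\mathbb EH_i=\mathbb EH'_i$ and $\mathbb E(H_i-H_j)^2\le\mathbb E(H'_i-H'_j)^2$ for all $i,j$. Then $\mathbb E\max_iH_i\le\mathbb E\max_iH'_i$.*

*(b) (Sudakov.) If $\mathbf x_1,\ldots,\mathbf x_K$ have mutual Euclidean distances at least $r$, then $r\sqrt{\log K}\le C\,\mathbb E\max_i\langle\mathbf g,\mathbf x_i\rangle$.*

*(c) (Gaussian concentration.) If $f_1,\ldots,f_K$ are $s$-Lipschitz, then $\mathbb E\max_if_i(\mathbf g)\le\max_i\mathbb Ef_i(\mathbf g)+s\sqrt{2\log K}$.*

The next lemma is Vitale's inequality [23], stated with arbitrary means.

**Lemma 2.** *For any Gaussian vector $(H_i)$ and any $\alpha>0$,*
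$$\mathbb E\exp\Big(\alpha\max_i\big\{H_i-\tfrac\alpha2\operatorname{Var}H_i\big\}\Big)\le\exp\big(\alpha\,\mathbb E\max_iH_i\big).$$

*Proof:* For Lipschitz $f$, let $\tilde f(\mathbf x)=\inf_{\mathbf y}\{f(\mathbf y)+\|\mathbf x-\mathbf y\|^2/2\}$. The infimum convolution inequality [24] states that $\mathbb E\exp\tilde f(\mathbf g)\le\exp\mathbb Ef(\mathbf g)$. Write $\alpha H_i=\langle\mathbf a_i,\mathbf g\rangle+b_i$ and take $f(\mathbf x)=\max_i\{\langle\mathbf a_i,\mathbf x\rangle+b_i\}$. Then $\tilde f(\mathbf x)\ge\max_i\{\langle\mathbf a_i,\mathbf x\rangle+b_i-\|\mathbf a_i\|^2/2\}$, which gives the claim. ∎

**Lemma 3.** *For a standard Gaussian variable $g$ and real $x,y$, we have $(\mathbb E|xg+y|)^2\le\kappa^2x^2+y^2$.*

*Proof:* By homogeneity and symmetry we may take $x=1$. The function $T(y)=\mathbb E(g+y)_+$ is a convolution of log-concave functions, so it is log-concave. Since $\mathbb E|g+y|=T(y)+T(-y)$ and $y=T(y)-T(-y)$,
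$$(\mathbb E|g+y|)^2-y^2=4T(y)T(-y)\le4T(0)^2=\kappa^2.\qquad∎$$

**Lemma 4** (fractional form of the Tutte–Nash-Williams theorem [25]). *If every nontrivial cut of a weighted multigraph has weight at least $s>0$, then there is a random spanning tree $T$ with $\mathbb P(e\in T)\le2w_e/s$ for all $e$.*

**Lemma 5** [26]. *Let $\sum_e\mathbf x_e\mathbf x_e^{\mathsf T}\preceq\mathbf I$ and $\sum_e\|\mathbf x_e\|^2\le k$ with $k\ge1$, and let $0<\eta<1$. There are scalars $s_e\ge0$, at most $Ck/\eta^2$ of them nonzero, such that $\sum_e(s_e-1)\mathbf x_e\mathbf x_e^{\mathsf T}$ has spectral norm at most $\eta$.*
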